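\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,lmodern,microtype,enumitem,booktabs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist{topsep=4pt,itemsep=2pt,parsep=0pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\eps}{\varepsilon}
\title{The Sharp Threshold for Consistent Submodular Maximization over Matroids:\\ Ratio $1/2$ with Constant Recourse under Insertions and Deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent A consistent algorithm keeps a valuable feasible set while its input changes, and alters few elements of that set per update. For monotone submodular objectives, sharp thresholds are known under a cardinality constraint with insertions only. For a matroid of rank $k$ with insertions and deletions, the best known guarantee is $1/4-\eps$ with $O(\eps^{-2}\log k)$ changes per update. We prove that the threshold for matroids is exactly $1/2$ and that a constant number of changes suffices to approach it. Our randomized polynomial-time algorithm achieves $1/2-\eps$ in expectation at every fixed time, and its worst-case recourse depends only on $\eps$. A deterministic version achieves the same ratio with constant amortized recourse. The main tool is a \emph{light-first} local search, which lets the most valuable part of a solution be recomputed without invalidating the rest. Conversely, any fixed improvement over $1/2$ requires $k^{\Omega(1)}$ changes at some update, even with unlimited computation, insertions only, a coverage objective and a partition matroid. We also show that deletions cost nothing under a cardinality constraint: the thresholds $2-\sqrt2$ for polynomially many queries and $2/3$ for unlimited queries remain attainable in fully dynamic streams.
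\end{abstract}

\section{Introduction}

Can a solution remain both stable and valuable when its elements may disappear, and when the constraint dictates which elements can replace one another? Consistent submodular maximization was introduced for a cardinality constraint and a growing ground set \cite{DFL24}. Its fully dynamic version over matroids \cite{DFL26} asks exactly this question.

Formally, let $f:2^V\to\mathbb R_{\ge0}$ be normalized, monotone and submodular, and let $\M$ be a matroid of rank $k$ on $V$. Each update inserts or deletes one element. Let $X_t$ be the set of active elements after update $t$, and let $\OPT_t$ be the largest value of an independent subset of $X_t$. The algorithm outputs an independent set $S_t\subseteq X_t$. It is an $\alpha$-approximation if $\E f(S_t)\ge\alpha\OPT_t$ for every $t$. It has \emph{worst-case recourse} $C$ if $|S_t\triangle S_{t-1}|\le C$ for every $t$ and every random outcome. It has \emph{amortized recourse} $C$ if, for every $t$, the first $t$ updates cause at most $Ct$ changes in expectation.

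For a cardinality constraint without deletions, the power of constant worst-case recourse is understood. The threshold is $2/3$ with unlimited computation \cite{DFL25}, and Fu, Zhang and Tao \cite{FZT26} proved that it is $2-\sqrt2$ with polynomially many queries. Both algorithms leave some capacity unused so that every recent arrival can be accepted. A matroid offers no such reserve, since an arrival may compete with one particular valuable element. For general matroids the best known ratio is $1/4$ even without deletions \cite{CK15}. With deletions, D\"utting et al.\ \cite{DFL26} obtain $1/4-\eps$ with recourse $O(\eps^{-2}\log k)$, and to our knowledge no positive constant ratio was known with recourse independent of $k$. This leaves two basic questions. \emph{Is constant recourse possible for matroids in fully dynamic streams? If so, what is the best ratio?}

We answer both. Constant recourse is possible, and the best ratio is $1/2$.

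\subsection{Our Results}

\begin{table}[t]
\centering\small
\caption{Ratios and worst-case recourse. All algorithms are efficient except our algorithm in the last row. Here $C_\eps=(1/\eps)^{O(1/\eps)}$.}\label{tab}
\smallskip
\begin{tabular}{lllll}
\toprule
Constraint & Deletions & Previous & This paper & Barrier\\
\midrule
Matroid & no & $\frac14$, $O(1)$ \cite{CK15} & $\frac12-\eps$, $C_\eps$ & $\frac12$ (this paper)\\[3pt]
Matroid & yes & $\frac14-\eps$, $O(\frac{\log k}{\eps^{2}})$ \cite{DFL26} & $\frac12-\eps$, $C_\eps$ & $\frac12$ (this paper)\\[3pt]
Cardinality & yes & $\frac12-\eps$, $O(\eps^{-2})$ \cite{DFL26} & $2-\sqrt2-\eps$, $O(\eps^{-3})$ & $2-\sqrt2$ \cite{FZT26}\\[3pt]
Cardinality & yes & $\frac12-\eps$, $O(\eps^{-2})$ \cite{DFL26} & $\frac23-\eps$, $O(\eps^{-3})$ & $\frac23$ \cite{DFL25}\\
\bottomrule
\end{tabular}
\end{table}

Table~\ref{tab} summarizes the results. The main theorem is the following.

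\begin{theorem}[Sharp threshold for matroids]\label{thm:main}
Let $\eps\in(0,1/2)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textbf{Worst-case recourse.} There is a randomized polynomial-time algorithm that, for every matroid and every oblivious sequence of insertions and deletions, satisfies
\[
\E f(S_t)\ge(1/2-\eps)\OPT_t,\qquad |S_t\triangle S_{t-1}|\le(1/\eps)^{O(1/\eps)}
\]
at every time $t$. The second bound holds for every random outcome.
\item \textbf{Amortized recourse.} There is a deterministic polynomial-time algorithm with $f(S_t)\ge(1/2-\eps)\OPT_t$ at all times and amortized recourse $(1/\eps)^{O(1/\eps)}$.
\item \textbf{Matching lower bound.} Let $m\ge2$ and $C\ge1$ be integers. No randomized algorithm with worst-case recourse $C$ has ratio above $1/2+3/m$ on insertion-only streams of rank at most $(2m^2C)^m$. None with amortized recourse $C$ has ratio above $1/2+3/m$ on fully dynamic streams of rank at most $(2^{m+2}m^2C)^m$. Both statements allow unlimited computation and hold for weighted coverage functions over partition matroids.
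\end{enumerate}
\end{theorem}

Thus every fixed ratio below $1/2$ needs only $O(1)$ changes per update, and every fixed ratio above $1/2$ needs $k^{\Omega(1)}$. Matroids and cardinality constraints share the offline ratio $1-1/e$ \cite{CCPV11}, but consistency separates them. For matroids, unlimited computation does not raise the threshold. Neither does a coverage objective, although both help under a cardinality constraint \cite{DFL25,FZT26}. Our recourse bound is exponential in $1/\eps$, and we do not claim that this dependence is optimal.

\paragraph{Cardinality constraints.}
Our second theorem removes the loss caused by deletions.

\begin{theorem}[Deletions under a cardinality constraint]\label{thm:card}
For a cardinality constraint and an oblivious fully dynamic stream, worst-case recourse $O(\eps^{-3})$ suffices for ratio $2-\sqrt2-\eps$ in polynomial time, and for ratio $2/3-\eps$ with unlimited computation.
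\end{theorem}

Both constants are optimal by the insertion-only lower bounds of \cite{FZT26} and \cite{DFL25}.

\subsection{Related Work}

\noindent\textbf{Consistency.}
Hiding a transition at a random time is due to \cite{DFL25}. Nested transitions at many scales appear in \cite{DFL26}, the work closest to ours. Its levels are recomputed on a timetable, which is the source of the factor $\log k$. We follow \cite{FZT26} in letting the output track an internal target and in removing old elements only when feasibility requires it. Other recent work treats a known future \cite{BDF26} and non-monotone objectives \cite{Agg26}, both for cardinality constraints without deletions.

\smallskip\noindent\textbf{Other dynamic models.}
Work on fully dynamic maximization usually minimizes queries per update \cite{CP22}. For matroids, ratios approaching $1/4$ are achievable with polylogarithmically many amortized queries \cite{BGH26}. Our algorithms use polynomial time per update. Competitive recourse \cite{BNW25,FKLS26} compares total movement with that of the best sequence of solutions, whereas our bounds are absolute.

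\smallskip\noindent\textbf{Origins of the tools.}
Local search gives ratio $1/2$ offline \cite{FNW78}. Our weights are Fujishige's lexicographically optimal base \cite{Fuj80}. Gupta and Levin \cite{GL20} used entropy-like potentials of marginal values to bound recourse in submodular cover. Separating weight scales by giving up a light band is familiar from dynamic matching \cite{GP13,BDL21}. The lower bound combines a hidden-element coverage construction in the style of \cite{FNSZ23} with rapidly shrinking groups, a device used in \cite{Agg26}. A computational barrier at $1/2$ for online welfare maximization appears in \cite{KPV13}. Theorem~\ref{thm:card} uses the inverse-marginal sampling of \cite{ZTG22}, which is also used in \cite{DFL26}.

\paragraph{Organization.}
Section~\ref{sec:pre} fixes the model and the weights, and Section~\ref{sec:ideas} outlines the arguments. Sections~\ref{sec:target}, \ref{sec:worst} and~\ref{sec:lower} prove parts (ii), (i) and (iii) of Theorem~\ref{thm:main}. Section~\ref{sec:card} proves Theorem~\ref{thm:card}. Appendix~\ref{app} bounds the running time.

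\section{Preliminaries}\label{sec:pre}

\subsection{Model}

The adversary fixes $f$, $\M$ and the updates before the algorithm's random choices. The algorithm does not know the length of the stream. It may make value and independence queries on sets of elements inserted so far, including elements that have since been deleted. Polynomial time means polynomially many queries and arithmetic operations at update $t$, in terms of $t$ and $1/\eps$. A reinserted element is treated as a new copy. We ignore loops and elements of value zero. Write $f(U\mid A)=f(U\cup A)-f(A)$ and $z(U)=\sum_{e\in U}z_e$.

\subsection{Egalitarian Weights}

Fix a set $A$ and put $g=f(\cdot\mid A)$. A vector $z\ge0$ on a set $B$ is \emph{feasible over $A$} if $z(U)\le g(U)$ for all $U\subseteq B$. The set $B$ is \emph{$\theta$-strong over $A$} if the constant vector $\theta$ is feasible. Both properties survive shrinking $A$ or $B$. We use the augmentation property of polymatroids \cite{Edm70}: if $z^0$ and $w$ are feasible, then some feasible $z$ with $z^0\le z\le\max\{z^0,w\}$ has coordinate sum at least that of $w$.

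For weights $w$ on $B$, let $B[\theta,\theta')=\{e\in B:\theta\le w_e<\theta'\}$. The next lemma is from \cite{Fuj80}. We include its short proof.

\begin{lemma}[Egalitarian weights]\label{lem:weights}
One can compute in polynomial time a vector $w$ on $B$ that is feasible over $A$ and has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $w(B[0,\theta))=g(B[0,\theta))$ for every $\theta$.
\item Every positive feasible $z$ on $B$ has $\min z\le\min w$ and $\sum_e\ln z_e\le\sum_e\ln w_e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B_1$ be a largest nonempty set minimizing $g(U)/|U|$, found by submodular minimization. Give its elements this ratio as their weight, and recurse on $B\setminus B_1$ with $g(\cdot\mid B_1)$. Maximality makes the successive ratios strictly increasing, which gives (a). For every $U$,
\[
w(U)\le\sum_p g(U\cap B_p\mid B_1\cup\dots\cup B_{p-1})\le g(U).
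\]
For (b), we have $\min z\le g(B_1)/|B_1|=\min w$ and
\[
\sum_e\ln\frac{z_e}{w_e}\le\sum_e\frac{z_e-w_e}{w_e}=\int_0^\infty(z-w)(B[0,\theta))\,\frac{d\theta}{\theta^2}\le0.\qedhere
\]
\end{proof}

\section{Techniques and Ideas}\label{sec:ideas}

\subsection{Light Elements First}

Greedy selects valuable elements first and fits the others around them. If one valuable element is deleted or displaced, all later choices may be wrong. We want the opposite dependence: the many light elements should be chosen without reference to the few heavy ones. Egalitarian weights provide this order. By Lemma~\ref{lem:weights}(a), the light elements receive their whole value, and heavier elements receive only what they add to it. Our local search evaluates a replacement for an element of weight $\theta$ against only the elements of weight below $K\theta$, where $K=O(1/\eps)$. It may therefore select several copies of a valuable element. The copies share its value, so none of them is indispensable.

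\subsection{Paying for Rebuilds}

We cut the solution into layers by weight. A \emph{rebuild} recomputes one layer and all heavier layers. A lighter layer still depends on a narrow band just above its upper boundary, which we call its \emph{shadow}, and we place boundaries so that shadows have little weight. Labels on the active elements ensure that an update removes at most one element from the solution, however many layers there are. A rebuild is performed only when it decreases a potential by a constant fraction of its size. Each update raises the potential by at most two. This gives constant amortized recourse.

\subsection{Hiding Transitions at All Scales}

For worst-case recourse, large rebuilds are allowed only at rare random times, and the output copies the internal solution heaviest element first. At a fixed time, each scale is unlikely to be in transition. This alone is not enough. There can be $\log k$ scales, and the distribution of value among them depends on the same random choices. We therefore compare two executions that differ only within a short interval. They share their light layers, so the certificate of either execution bounds the heavy weights of the other. This removes the correlation at the cost of a factor that depends only on $\eps$.

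\subsection{The Lower Bound and Cardinality Constraints}

The hard instance arrives in stages of rapidly decreasing size, so later stages supply too little recourse to revise earlier ones. In each stage one option is hidden among symmetric alternatives, and only the next stage reveals it. The partition matroid makes the algorithm choose among these options in every stage. Under a cardinality constraint it could keep all options of the small stages. We use that freedom in Section~\ref{sec:card}, where a small random buffer makes every element outside it cheap to delete.

\section{A Deterministic Target with Constant Amortized Recourse}\label{sec:target}

We prove ratio $1/2-O(\eps)$, which suffices after rescaling $\eps$. Assume that $1/\eps\ge10$ is an integer, and set
\[
K=10/\eps,\qquad \Lambda=K^{1/\eps+1},\qquad \delta=\frac{\eps}{24\Lambda^3},\qquad \rho=4/\delta .
\]
This section maintains an independent \emph{target} $T$. The procedure is deterministic given a sequence of \emph{budgets} $\beta_t\in(0,\infty]$. We assume only that
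\begin{equation}\label{eq:budget}
\text{for every $d\ge1$, any $d$ consecutive times include a time with budget at least $\rho d$.}
\end{equation}

\subsection{Light-First Local Search}

The input is a set $A$, a pool $P$ disjoint from $A$, a floor $b>0$, and an independent set $B\subseteq P$ that is $b$-strong over $A$. Let $g=f(\cdot\mid A)$, and let $w$ always denote the egalitarian weights of the current $B$. For $o\in P$ define
\[
\pi_B(o)=\begin{cases}
w_o&\text{if }o\in B,\\
\min\{w_e:e\ne o\text{ lies on the circuit of }B+o\}&\text{if $B+o$ is dependent},\\
b&\text{otherwise.}
\end{cases}
\]
Call $o\in P\setminus B$ a \emph{violator} if
\[
g\bigl(o\mid B[0,K\pi_B(o))\bigr)>(1+\eps)\pi_B(o).
\]
While a violator exists, choose one, preferring those not spanned by $B$. Add it to $B$, and if this creates a circuit, remove the lightest other element of the circuit. Ties are broken by insertion order.

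\begin{lemma}[Local search]\label{lem:search}
The search terminates. Throughout, $B$ is independent and $b$-strong over $A$, and its span never shrinks.
\end{lemma}
\begin{proof}
Independence and the claim about the span are clear. Consider a move with violator $o$, and put $\theta=\pi_B(o)\ge b$ and $L=B[0,K\theta)$. Let $z^0$ equal $w$ on $L$, equal $(1+\eps)\theta$ on $o$, and vanish elsewhere. It is feasible because $o$ is a violator. Augment it towards $w$, with $w_o=0$. The resulting feasible $z$ agrees with $z^0$ on $L+o$. On $B\setminus L$ it is at most $w$, with total deficit at most $2\theta$. Hence $z\ge(K-2)\theta$ on $B\setminus L$, and all coordinates of $z$ are at least $b$. The new set is therefore $b$-strong.

A swap removes an element of weight $\theta$. By Lemma~\ref{lem:weights}(b), it increases $\sum_{e\in B}\ln w_e$ by at least
\begin{equation}\label{eq:gain}
\ln(1+\eps)-\frac{2\theta}{(K-2)\theta}\ge\frac\eps4 .
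\end{equation}
Every other move increases $|B|$, so no set is visited twice.
\end{proof}

\subsection{Layers and Rebuilds}

\paragraph{The state.}
For each level $j\in\mathbb Z$ we keep
\begin{itemize}
\item a \emph{boundary} $b_j\in\{\Lambda^jK^a:a=0,\dots,1/\eps-1\}$;
\item a \emph{layer} $A_j$ of inserted elements, with weights $w_e\in[b_j,b_{j+1})$, and a \emph{live part} $T_j\subseteq A_j$ consisting of active elements;
\item a \emph{shadow} $Z_j$ of inserted elements and a number $\sigma_j\ge0$.
\end{itemize}
Note that $\Lambda^j\le b_j$ and $K^2b_j\le\Lambda^{j+1}$. Every element $o$ of the active set $X$ also has a \emph{label} $\pi(o)\in(0,\infty]$. The \emph{pool} of level $j$ is $P_j=\{o\in X:\pi(o)\ge b_j\}$. The target is $T=\bigcup_jT_j$, and notation such as $A_{<j}$ or $T_{\ge j}$ denotes a union over levels. Initially all sets are empty, $b_j=\Lambda^j$ and $\sigma_j=0$. We maintain three invariants.
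\begin{enumerate}[label=(I\arabic*)]
\item The weights on $A_j$ are feasible over $A_{<j}$. Moreover $f(A_j\mid A_{<j})=w(A_j)$ and $f(A_j\cup Z_j\mid A_{<j})=w(A_j)+\sigma_j$.
\item Each active $e\in A_j$ has $\pi(e)=w_e$. Each active $o$ with $\pi(o)\in[b_j,b_{j+1})$ has $f(o\mid A_{\le j}\cup Z_j)\le(1+\eps)\pi(o)$.
\item For each $\theta$, the set $\{e\in T:w_e=\theta\}$ is independent after contracting $\{o\in X:\pi(o)>\theta\}$.
\end{enumerate}
By (I1) and submodularity, the weights on $A_{\ge j}$ are feasible over $A_{<j}$. In particular, $f(T')\ge w(T')$ for all $T'\subseteq T$. Applying (I3) in decreasing order of weight shows that $T$ is independent, and more generally:
\begin{equation}\label{eq:skew}
\begin{gathered}
\text{if $U\subseteq X$ is independent and all weights in $T'\subseteq T$ are below all labels in $U$,}\\
\text{then $U\cup T'$ is independent.}
\end{gathered}
\end{equation}

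\paragraph{Processing an update.}
A deleted element leaves $X$ and $T$, but it remains in its layer and in any shadow. An inserted element $x$ receives label $\infty$. If the other active elements span $x$, let $\theta$ be the largest label such that those with label at least $\theta$ span $x$. If (I3) now fails for $\theta$, remove from $T$ one element of weight $\theta$ that restores it. That element also remains in its layer.

\paragraph{Candidates.}
The \emph{candidate at level $j$} is the following state. Run the local search with $A=A_{<j}$, $P=P_j$ and $b=b_j$, starting from $T_{\ge j}$. Let $B$ be the result and $w$ its egalitarian weights. For every $l>j$, let $b_l$ be the smallest allowed value that minimizes $w(B[b_l,Kb_l))$. For every $l\ge j$, set
\[
A_l=T_l=B[b_l,b_{l+1}),\qquad Z_l=B[b_{l+1},Kb_{l+1}),\qquad\sigma_l=w(Z_l).
\]
Relabel $P_j$ by $\pi_B$. Everything else, including $b_j$, is unchanged. Adopting this state is a \emph{rebuild at level $j$}.

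\paragraph{When to rebuild.}
Define
\[
N_j=|T_{\ge j}|,\qquad G_j=|A_{\ge j}\setminus T|,\qquad
\Phi_j=\sum_{l\ge j}\frac{\sigma_l}{\Lambda^{l+2}},\qquad
\Theta_j=G_j-N_j+\delta\Phi_j,
\]
and let $a_j=(w(A_j)+\sigma_j)/\Lambda^{j+2}$ be the \emph{load} of layer $j$. The candidate at level $j$ is \emph{profitable} if adopting it would decrease $\Theta_j$ by more than $\delta^2|B|$. It is \emph{affordable} at time $t$ if $|B|\le\beta_t$ and the current loads satisfy $a_l\le\beta_t$ for all $l\ge j$.

Step $t$ first processes update $t$. It then rebuilds at the lowest level whose candidate is profitable and affordable, if there is such a level. Appendix~\ref{app} shows that all sufficiently low levels have the same candidate and qualify together. If they qualify, we adopt this common candidate, and we may regard it as a rebuild at any sufficiently low level.

\begin{lemma}[Invariants]\label{lem:inv}
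Invariants \textup{(I1)--(I3)} are preserved. In a candidate at level $j$ with set $B$, every $l\ge j$ satisfies $a_l\le|B|$ and
\begin{equation}\label{eq:phi}
\Phi_l\le\eps\sum_{e\in B[b_l,\infty)}\min\{w_e/\Lambda^{l+2},1\}.
\end{equation}
\end{lemma}
\begin{proof}
An update cannot violate (I1) or (I2), and a deletion cannot violate (I3). Consider an insertion of $x$ and a weight $\theta'$. If the old elements with label at least $\theta'$ do not span $x$, contracting $x$ does not affect them. If those with label above $\theta'$ span $x$, contracting $x$ changes nothing. So only $\theta'=\theta$ can fail. Contracting one element lowers a rank by at most one, so one removal restores (I3).

After a rebuild at level $j$, invariant (I1) follows from feasibility and Lemma~\ref{lem:weights}(a). For (I2), there is no violator, and a label $\pi(o)\in[b_l,b_{l+1})$ with $l\ge j$ satisfies $B[0,K\pi(o))\subseteq A_{\le l}\cup Z_l$. All new labels are at least $b_j$, so $P_j$ is unchanged and (I3) persists for $\theta<b_j$. For $\theta\ge b_j$, every element with label above $\theta$ is spanned by the elements of $B$ with weight above $\theta$. Independence of $B$ gives (I3).

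The sets $A_l$ and $Z_l$ are disjoint subsets of $B$ with weights below $\Lambda^{l+2}$, so $a_l\le|B|$. The $1/\eps$ possible shadows of level $l$ are disjoint subsets of $B[\Lambda^{l+1},\Lambda^{l+2})$. Hence $\sigma_l\le\eps\,w(B[\Lambda^{l+1},\Lambda^{l+2}))$, and summing over levels gives \eqref{eq:phi}.
\end{proof}

\subsection{Every Level Stays Nearly Fresh}

The number $G_j$ counts elements that have left the target since their layer was built. We also need to count elements that could join it. Let $D_j$ be the largest size of a set $U\subseteq P_j\setminus T$ that is $b_j$-strong over $A_{<j}$ and has $U\cup T_{\ge j}$ independent. Put $Y_j=N_j+D_j\le k$. The algorithm does not compute these quantities.

\begin{lemma}[Slow change]\label{lem:drift}
The following hold for every $j$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $Y_{j+1}\le Y_j$. Every independent subset of $P_j$ that is $b_j$-strong over $A_{<j}$ has size at most $Y_j$.
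\item Processing an update lowers $N_j$ and $Y_j$ by at most one each, raises $G_j$ by at most one, and raises $D_j$ by at most two.
\item A rebuild at a level $i\ge j$ does not change $b_j$, $A_{<j}$ or $P_j$. It does not lower $N_j$ or $Y_j$, and it does not raise $G_j$ or $D_j$. After a rebuild at a level $i\le j$, the set $T_{\ge j+1}$ spans $P_{j+1}$, and $G_j=D_{j+1}=0$.
\item The set $B$ of the candidate at level $j$ satisfies $N_j+D_{j+1}/2\le|B|\le Y_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By \eqref{eq:skew}, a set $U$ admissible for $D_{j+1}$ is admissible for $D_j$. For the second claim, augment $T_{\ge j}$ from the given set.

(b) An update removes at most one element from $T$, and at most one from an optimal $U\cup T_{\ge j}$. Conversely, a set $U$ admissible after the update becomes admissible before it once we discard the inserted element and at most one more element, to make room for the one that left $T$.

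(c) For $i\ge j$, the span of $T_{\ge j}$ can only grow. So a set admissible afterwards was admissible before. Augmenting the new $T_{\ge j}$ from an old optimal $U\cup T_{\ge j}$ uses only elements of $U$, so $Y_j$ does not drop. The other claims follow from the definition of a rebuild.

(d) The upper bound follows from (a) and Lemma~\ref{lem:search}. For the lower bound, write $b=b_j$ and $g=f(\cdot\mid A_{<j})$. Consider the first moment at which the search has no unspanned violator. Its set is then $B'=T_{\ge j}\cup Q$, where $|Q|\le|B|-N_j$. Let $w'$ be its egalitarian weights, and let $L$ consist of its elements with $w'_e<Kb$. By submodularity and Lemma~\ref{lem:weights},
\[
g(L\mid A_j)\le g(L)-g(L\cap T_j)\le w'(L\setminus T_j)\le Kb\,(|L\cap T_{>j}|+|Q|).
\]
The set $T_{>j}$ is $K^2b$-strong over $A_{\le j}$, so $K^2b\,|L\cap T_{>j}|\le g(L\mid A_j)$. It follows that $g(L\mid A_j)\le2Kb|Q|$.

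Let $U$ attain $D_{j+1}$. Since $U\cup T_{\ge j}$ is independent, some $U'\subseteq U\setminus B'$ with $|U'|\ge|U|-|Q|$ has $B'\cup U'$ independent. No element of $U'$ is a violator. Therefore
\[
K^2b\,|U'|\le g(U'\mid A_j)\le g(L\mid A_j)+\sum_{u\in U'}g(u\mid L)\le2Kb|Q|+2b|U'|.
\]
This gives $|U'|\le|Q|$, and hence $D_{j+1}\le2|Q|$.
\end{proof}

A shadow is light compared with the set $B$ that created it, but that set may later be deleted. Part (b) of the next lemma shows that a suitable comparison set is always active. This is the purpose of the term $\Phi_j$ in the potential.

\begin{lemma}[Freshness]\label{lem:fresh}
At the end of every step, each level $j$ has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G_j+D_{j+1}/2\le3\delta Y_j$.
\item There are an independent set $O\subseteq P_j$ and a vector $z\in[b_j,\Lambda^{j+2}]^O$, feasible over $A_{<j}$, with $\sigma_j\le\eps z(O)+3\delta\Lambda^{j+2}Y_j$.
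\item $a_j\le2Y_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on time. The initial state is trivial. Let $y$ be the value of $Y_j$ at the end of step $t$, and let $d=\lfloor\delta y\rfloor<t$. We claim that, at the end of some step $s\in[t-d,t]$,
\begin{equation}\label{eq:fresh}
G_j+D_{j+1}/2\le\delta y,\qquad\sigma_j\le\eps z(B^*)+2\delta\Lambda^{j+2}y,
\end{equation}
and no rebuild at a level at most $j$ occurs in $(s,t]$. Here $B^*\subseteq P_j$ is independent and $z\in[b_j,\Lambda^{j+2}]^{B^*}$ is feasible over $A_{<j}$.

If a rebuild at a level at most $j$ occurs in $[t-d,t]$, take the last one. Let $B^*=B[b_j,\infty)$ and $z=\min\{w,\Lambda^{j+2}\}$ for its set $B$ and weights $w$. Lemma~\ref{lem:drift}(c) and \eqref{eq:phi} give the claim.

Otherwise choose $s\in[t-d,t]$ with $\beta_s\ge\rho(d+1)$. By Lemma~\ref{lem:drift}(b,c), we have $Y_j\le y+d+1$ at the end of step $s-1$, and $Y_j\le y+d$ after update $s$ is processed. The candidate at level $j$ in step $s$ thus has $|B|\le y+d\le2y$. By induction and Lemma~\ref{lem:drift}(a), all loads at levels $l\ge j$ are at most $2(y+d+1)\le\rho(d+1)$. The candidate is affordable, so it is not profitable. Let $B^*=B$ and $z=\min\{w,\Lambda^{j+2}\}$, using the candidate's weights. Then \eqref{eq:phi} gives
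\[
(|B|-N_j)+G_j+\delta\Phi_j\le\delta^2|B|+\delta\eps\,z(B)/\Lambda^{j+2}.
\]
The right side is at most $2y(\delta^2+\delta\eps)\le\delta y$. Lemma~\ref{lem:drift}(d) and $\Phi_j\ge\sigma_j/\Lambda^{j+2}$ now give \eqref{eq:fresh}. A rebuild at a higher level in step $s$ preserves both bounds. This proves the claim.

In each of the at most $d$ remaining steps, $G_j+D_{j+1}/2$ rises by at most two. This proves (a). The data $b_j$, $A_{<j}$ and $\sigma_j$ do not change, and at most $d$ elements of $B^*$ leave $P_j$, all by deletion. The surviving elements form a set $O$ satisfying (b). Finally, $|A_j|\le N_j+G_j$ and $|O|\le y$, so $a_j\le(1+\eps+6\delta)y\le2y$.
\end{proof}

\subsection{The Approximation Guarantee}

The following lemma bounds any weighted independent set by a range of layers. We apply it to shadows, to the optimum, and in Section~\ref{sec:worst} to a second execution.

\begin{lemma}[Comparison]\label{lem:compare}
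Let $i\le h$. Let $O\subseteq P_i$ be independent, and let $z\in[b_i,b_{h+1}]^O$ be feasible over $A_{<i}$. Define $\nu(\theta)=Y_i$ for $\theta<b_i$, and $\nu(\theta)=|\{e\in T:w_e>\theta\}|+D_l$ for $\theta\in[b_l,b_{l+1})$ with $l\ge i$. Then
\[
z(O)\le\sum_{l=i}^h\bigl(w(A_l)+\sigma_l\bigr)+(1+\eps)\int_0^{b_{h+1}}\min\{|O|,\nu(\theta)\}\,d\theta .
\]
\end{lemma}
\begin{proof}
\emph{Assigning charges.} Set $H_i=O$. For $l=i,\dots,h$, suppose that $H_l\subseteq P_l$ is $b_l$-strong over $A_{<l}$. Give each $o\in H_l\setminus P_{l+1}$ the charge $c_o=\pi(o)$. If $l<h$, choose a maximal $L\subseteq H_l\cap P_{l+1}$ with $f(L\mid A_{\le l})\le b_{l+1}|L|$, and give its elements charge $b_{l+1}$. Let $H_{l+1}=(H_l\cap P_{l+1})\setminus L$. By maximality and subadditivity, this set is $b_{l+1}$-strong over $A_{\le l}$. If $l=h$, give the elements of $O^+=H_h\cap P_{h+1}$ charge $b_{h+1}$.

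Clearly $z(O^+)\le c(O^+)$. Put $O^-=O\setminus O^+$ and $\Gamma=\bigcup_{l=i}^h(A_l\cup Z_l)$. Invariants (I1) and (I2) and the choice of the sets $L$ give
\[
z(O^-)\le f(\Gamma\mid A_{<i})+f(O^-\mid A_{<i}\cup\Gamma)\le\sum_{l=i}^h\bigl(w(A_l)+\sigma_l\bigr)+(1+\eps)c(O^-).
\]

\emph{Counting large charges.} Let $O_\theta=\{o:c_o>\theta\}$, so that $c(O)=\int_0^{b_{h+1}}|O_\theta|\,d\theta$. It remains to show $|O_\theta|\le\nu(\theta)$. For $\theta<b_i$ this is Lemma~\ref{lem:drift}(a). For $\theta\in[b_l,b_{l+1})$, we have $O_\theta\subseteq H_l$. All labels in $O_\theta$ exceed $\theta$, since no charge exceeds its label. By \eqref{eq:skew}, the disjoint union $O_\theta\cup\{e\in T_{\ge l}:w_e\le\theta\}$ is independent. Augmenting $T_{\ge l}$ from it adds at least $|O_\theta|-|\{e\in T:w_e>\theta\}|$ elements of $H_l$. This number is at most $D_l$.
\end{proof}

\begin{theorem}[Value of the target]\label{thm:target}
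Let $W=w(T)$. At the end of every step $t$,
\[
\sum_j\Lambda^jY_j\le4W\qquad\text{and}\qquad W\le\OPT_t\le(2+19\eps)W.
\]
\end{theorem}
\begin{proof}
\emph{Stale levels.} The sum $\mathcal Y=\sum_j\Lambda^jY_j$ is finite, since $Y_j\le k$ and $Y_j=0$ for large $j$. We have $\sum_j\Lambda^jN_j\le2W$. Lemma~\ref{lem:fresh}(a) gives $\sum_j\Lambda^jD_j\le6\delta\Lambda\mathcal Y\le\mathcal Y/2$. Hence $\mathcal Y\le4W$. By the choice of $\delta$,
\begin{equation}\label{eq:errors}
\sum_jb_{j+1}D_j\le6\delta\Lambda^3\mathcal Y\le\eps W,\qquad
\sum_jw(A_j\setminus T)\le\sum_j3\delta\Lambda^{j+2}Y_j\le\eps W.
\end{equation}

\emph{Shadows.} Apply Lemma~\ref{lem:compare} with $i=j$ and $h=j+1$ to the set from Lemma~\ref{lem:fresh}(b). Its weight $z(O)$ is at most
\[
\sum_{l=j}^{j+1}\bigl(w(A_l)+\sigma_l+2b_{l+1}D_l\bigr)+2\sum_{e\in T_{\ge j}}\min\{w_e,b_{j+2}\}.
\]
For $e\in T_p$ we have $\sum_{j\le p}\min\{w_e,b_{j+2}\}\le2w_e+2b_p\le4w_e$. Put $\sigma=\sum_j\sigma_j$. By \eqref{eq:errors}, the displayed bounds sum over $j$ to at most $(10+6\eps)W+2\sigma$. Thus $\sigma\le\eps(11W+2\sigma)+\eps W$, which gives $\sigma\le15\eps W$.

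\emph{The optimum.} Order an optimal set arbitrarily, let $z$ list its successive marginals, and discard the zero coordinates. This vector is feasible over $\varnothing$ and has total $\OPT_t$. Apply Lemma~\ref{lem:compare} with $i$ so small that $A_{<i}=\varnothing$, $P_i=X$ and $z\ge b_i$, and with $h$ large. We obtain
\[
\OPT_t\le(1+\eps)W+15\eps W+(1+\eps)^2W\le(2+19\eps)W.
\]
Finally, $W\le f(T)\le\OPT_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
Take $\beta_t=\infty$ for all $t$ and output $T$. Theorem~\ref{thm:target} gives the ratio. Let $\Theta$ be the common value of $\Theta_j$ for all sufficiently low $j$. It starts at zero, rises by at most two per update, and is at least $-t$ at time $t$. A rebuild lowers it by more than $\delta^2|B|$ and changes at most $2|B|$ elements of $T$. So the first $t$ steps make at most $(1+6/\delta^2)t$ changes.
\end{proof}

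\section{Constant Worst-Case Recourse}\label{sec:worst}

Set $C_0=10^5\Lambda^4\rho/\eps$ and $C=\lceil2C_0/\delta+3/\delta^2\rceil=(1/\eps)^{O(1/\eps)}$.

\subsection{Random Budgets and the Output}

For each $p\ge0$, independently choose a uniform \emph{cut time} in $\{2^p,\dots,2^{p+1}-1\}$ and give it infinite budget. Process each maximal interval of remaining times recursively, as follows. For a nonempty interval $I$, exclude its first and last $\lfloor|I|/4\rfloor$ times, and choose a uniform \emph{split time} among the rest. Give it budget $\rho|I|$, and recurse independently on the parts of $I$ before and after it. We call the intervals that arise \emph{nodes}.

A node $I$ has at least $|I|/2$ possible split times, and its children have length at most $3|I|/4$. Property \eqref{eq:budget} always holds: a window without a cut time contains the split time of the smallest node that contains the window.

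Order $T$ by decreasing weight, breaking ties by insertion order. The \emph{position} of an element is its index in this order. In each step, we update the target and remove the deleted element, if any, from the output $S$. We then repeat the following operation $C$ times, or until $T\subseteq S$. Insert the first element of $T\setminus S$ into $S$, and if this creates a circuit, remove an element of the circuit that is not in $T$. Such an element exists because $T$ is independent.

The output is independent and has recourse at most $2C+1$. An element of $S$ stays in $S$ for as long as it stays in $T$. Also,
\begin{equation}\label{eq:output}
f(S_t)\ge w(T)-w(T\setminus S_t).
\end{equation}
It remains to bound the expected missing weight $w(T\setminus S_t)$ at a fixed time $t$.

\subsection{Missing Elements Come from Recent Large Rebuilds}

\begin{lemma}[Tracking]\label{lem:track}
Let $e\in T_j\setminus S_t$ have position $r$ at the end of step $t$. Let $s\le t$ be the time of the last rebuild at a level at most $j$, and let $B$ be its set. Then
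\[
C_0(t-s+1)\le\min\{|B|,2r\}\qquad\text{and}\qquad r\le2|B|.
\]
\end{lemma}
\begin{proof}
Let $r_0\le|B|$ be the position of $e$ at the end of step $s$. At that moment $T_{\ge j+1}$ spans $P_{j+1}$, $G_{j+1}=0$, and $\Phi_{j+1}\le r_0$ by \eqref{eq:phi}. All rebuilds in $(s,t]$ are at levels above $j$. In each of these steps, the rank of $P_{j+1}$ grows by at most one and $N_{j+1}$ drops by at most one. So $N_{j+1}$ stays within $t-s$ of its value at time $s$. Since each update removes at most one element from $T$, we also have $|r-r_0|\le t-s$.

Each update raises $\Theta_{j+1}$ by at most two, and its net decrease from time $s$ to time $t$ is at most $\delta r_0+(t-s)$. By profitability, the sets of the rebuilds in $(s,t]$ have total size at most $(\delta r_0+3(t-s))/\delta^2$.

The element $e$ was missing at the end of each of the steps $s,\dots,t$. Each of these steps therefore inserted $C$ elements that preceded $e$. Such an element either preceded $e$ in $B$ or came from a later rebuild, and it is inserted at most once per rebuild that selects it. Consequently
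\[
C(t-s+1)\le r_0+\frac{\delta r_0+3(t-s)}{\delta^2},
\]
which gives $r_0\ge C_0(t-s+1)$. In particular, $r_0/2\le r\le2r_0$.
\end{proof}

\subsection{Comparing Two Executions}

For a state and numbers $r,m>0$, define
\[
F(r,m)=\frac{12}{r}\sum_{l:\;24\Lambda^2Y_l\ge r}\Lambda^{l+2}\min\{Y_l,m\}.
\]

\begin{lemma}[Stability of weights]\label{lem:stable}
Consider two executions on the same input whose budgets satisfy \eqref{eq:budget}, agree before time $u$, and are at most $m$ throughout $[u,t]$. In the first execution, let $e$ have position $r\le2m$ at the end of step $t$, and suppose that its layer was built during $[u,t]$. Then $w_e\le F'(r,m)$, where $F'$ is evaluated in the second execution at the end of step $t$.
\end{lemma}
\begin{proof}
Primes refer to the second execution at time $t$. Let $i$ be the lowest level at which either execution rebuilds during $[u,t]$. By Lemma~\ref{lem:drift}(c), the executions have the same $b_i$, $A_{<i}$ and $P_i$ at time $t$.

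We first show that $a'_l\le m$ for every $l\ge i$. If the second execution built layer $l$ during $[u,t]$, this follows from Lemma~\ref{lem:inv}. Otherwise that layer belongs to the common state before time $u$, and the first execution replaced it during $[u,t]$. The first rebuild to do so was affordable, so again $a'_l\le m$. Together with Lemma~\ref{lem:fresh}(c), this gives $a'_l\le2\min\{Y'_l,m\}$.

Let $O$ consist of the first $r$ elements of the first execution's target. It is an independent subset of $P_i$, it is $w_e$-strong over $A_{<i}$, and $w_e\ge b_i$. Choose $h\ge i$ with $b'_h\le w_e<b'_{h+1}$. Apply Lemma~\ref{lem:compare} in the second execution to the constant vector $w_e$ on $O$. Since $\nu\le Y'_l$ on level $l$,
\[
rw_e\le\sum_{l=i}^h\Lambda^{l+2}\bigl(a'_l+2\min\{r,Y'_l\}\bigr)\le6\sum_{l\le h}\Lambda^{l+2}\min\{Y'_l,m\}.
\]
The terms with $24\Lambda^2Y'_l<r$ contribute at most $(r/4)\sum_{l\le h}\Lambda^l\le rw_e/2$. Subtracting them proves the lemma.
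\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
Fix $t$. Attribute each missing element to the time $s$ in Lemma~\ref{lem:track}.

\emph{Cut times.} Since $|B|\le t$, we have $t-s+1\le t/C_0$. Each time in this range is a cut time with probability at most $4/t$. The missing weight is always at most $\OPT_t$. So cut times contribute at most $4\OPT_t/C_0$ in expectation.

\emph{Split times.} Suppose that $s$ is the split time of a node $I$, and put $m=\rho|I|$. Then $t-s+1\le m/C_0\le|I|/4$, so $t\in I$. Moreover, the missing element has a position $r\le2m$ with $t-s+1\le2r/C_0$.

Reveal the cut times, and then reveal the nodes containing $t$ one at a time, from the largest down. Suppose that we have reached $I$. Let $\mathcal F$ record $I$ and all budgets outside $I$. Conditional on $\mathcal F$, the splits inside $I$ have their original distribution, and any two outcomes satisfy the hypotheses of Lemma~\ref{lem:stable} with $u=\min I$. Averaging that lemma over the second execution shows that a missing element attributed to $I$ in position $r$ has weight at most $\E[F(r,m)\mid\mathcal F]$. This bound is determined by $\mathcal F$. The conditional probability that such an element exists is at most
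\[
\frac{2r/C_0}{|I|/2}=\frac{4\rho r}{C_0m}.
\]
Level $l$ appears in $F(r,m)$ for at most $24\Lambda^2\min\{Y_l,m\}$ positions $r\le2m$. The conditional expected weight attributed to $I$ is therefore at most
\[
\sum_{r\le2m}\frac{4\rho r}{C_0m}\,\E[F(r,m)\mid\mathcal F]
\le\frac{1152\Lambda^4\rho}{C_0}\,\E\Bigl[\sum_l\Lambda^l\,\frac{\min\{Y_l,m\}^2}{m}\Bigm|\mathcal F\Bigr].
\]
Take expectations and sum over the nodes containing $t$. On every outcome, each successive value of $m$ is at most $3/4$ of the previous one. Hence
\[
\sum_m\frac{\min\{Y_l,m\}^2}m=\sum_{m\le Y_l}m+\sum_{m>Y_l}\frac{Y_l^2}m\le8Y_l.
\]
Theorem~\ref{thm:target} gives $\sum_l\Lambda^lY_l\le4\OPT_t$. Altogether,
\[
\E\,w(T\setminus S_t)\le\frac{4+36864\Lambda^4\rho}{C_0}\OPT_t\le\eps\OPT_t.
\]
By \eqref{eq:output} and Theorem~\ref{thm:target}, $\E f(S_t)\ge(1/2-6\eps)\OPT_t$. Rescaling $\eps$ completes the proof.
\end{proof}

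\section{A Matching Lower Bound}\label{sec:lower}

\subsection{The Coverage Instance}

Fix $m\ge2$ and positive integers $k_1,\dots,k_m$. Consider a finite probability space with the following independent variables. For $p\in[m]$, the variable $\chi_p$ is uniform on $[k_p]$. For $p,v\in[m]$, the bit $\xi_{p,v}$ equals one with probability $q_p=1/(m-p+1)$. Elements are events, and $f(S)$ is the probability of the union of the events in $S$. This is a weighted coverage function.

Given $h_1,\dots,h_{m-1}\in[m]$, \emph{stage $p$} consists of the $mk_p$ elements
\[
E_{p,a,v}=\{\chi_p=a,\ \xi_{p,v}=1,\ \xi_{1,h_1}=\dots=\xi_{p-1,h_{p-1}}=0\},\qquad a\in[k_p],\ v\in[m].
\]
An independent set contains at most one element for each pair $(p,a)$. Put $h_m=1$, and call $E_{p,a,v}$ \emph{hidden} if $v=h_p$. Stages $1,\dots,p$ do not depend on $h_p$.

\begin{lemma}[Value gap]\label{lem:gap}
The optimum over all $m$ stages is one. If an independent set $S$ contains $x_pk_p$ hidden elements of stage $p$, then
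\[
f(S)\le\frac{m+1}{2m}+\frac1m\sum_{p<m}x_p.
\]
\end{lemma}
\begin{proof}
Let $\Omega_j$ be the event that $j$ is the first index with $\xi_{j,h_j}=1$. Since $\prod_{p\le j}(1-q_p)=1-j/m$, these events partition the space into $m$ parts of equal probability. The hidden elements of stage $j$ split $\Omega_j$ into $k_j$ equal parts. So the hidden elements form an independent set of value one.

Condition on $\Omega_j$ and on all $\chi_p$. No element of a stage after $j$ can occur. For each $p\le j$, the set $S$ has at most one element with indices $(p,\chi_p)$. If that element is not hidden, it occurs independently with probability $q_p$. The non-hidden elements of $S$ thus cover at most a fraction $j/m$ of $\Omega_j$. These fractions give the first term, which already counts all of $\Omega_m$. Hidden elements of the other stages add at most the second term.
\end{proof}

\subsection{Proof of the Recourse Bounds}

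\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(iii)}]
In both cases we construct a random input and a time at which all $m$ stages are active and $\E x_p\le2/m$ for all $p<m$. Lemma~\ref{lem:gap} then bounds the expected ratio by $1/2+3/m$, and averaging fixes an input and a time.

\emph{Worst-case recourse.} Let $k_p=(2m^2C)^{m-p}$, choose the $h_p$ independently and uniformly, and insert the stages in order. The output at the end of stage $p<m$ is independent of $h_p$, so it contains at most $k_p/m$ hidden elements of that stage in expectation. At most $2mk_{p+1}$ updates follow. They permit at most $2mCk_{p+1}=k_p/m$ changes. Hence $\E x_p\le2/m$ at the end. The rank is $\sum_pk_p\le(2m^2C)^m$.

\emph{Amortized recourse.} Let $\lambda=2^{m+1}m^2C$. A \emph{round of type $p$}, given $h_1,\dots,h_{p-1}$, begins by inserting fresh copies of stage $p$. If $p<m$, it then runs $\lambda$ rounds of type $p+1$, each with a fresh uniform $h_p$. It ends by deleting its copies of stage $p$. The input is one round of type $1$.

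Let $L_p$ be the length of a round of type $p$. Set $k_m=1$ and $k_p=2^mmCL_{p+1}$. Then $L_m=2m$ and $L_p=2mk_p+\lambda L_{p+1}=2\lambda L_{p+1}$. The rank is at most $L_1\le(2\lambda)^m$. There are $\lambda^p$ rounds of type $p+1$, so a uniformly chosen one contains at most
\[
CL_1/\lambda^p=2^pCL_{p+1}\le k_p/m
\]
changes in expectation. The output just before it begins is independent of its $h_p$. Now inspect a uniformly chosen round of type $m$ just after its insertions. The enclosing round of each type is uniformly distributed, so again $\E x_p\le2/m$.
\end{proof}

\section{Deletions under a Cardinality Constraint}\label{sec:card}

Let $\OPT_\kappa(Y)$ be the largest value of a set of at most $\kappa$ elements of $Y$. Following \cite[Definition~3.1]{DFL25}, a procedure $\mathcal A$ is \emph{$\alpha$-addition robust} if, given $Y$ and $\kappa$, it queries only subsets of $Y$ and returns a random $A\subseteq Y$ with $|A|\le\kappa$ such that
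\[
\E f(A\cup R)\ge\alpha\OPT_\kappa(Y\cup R)\qquad\text{for every fixed }R\subseteq V\setminus Y.
\]
Such procedures exist with $\alpha=2-\sqrt2$ in polynomial time \cite[Sections~2.1 and~4]{FZT26}, and with $\alpha=2/3$ given unlimited computation \cite[Section~5.1]{DFL25}. We show that any such procedure gives ratio $\alpha-\eps$ in fully dynamic streams.

\begin{lemma}[A buffer for deletions]\label{lem:buffer}
Let $q,\kappa\ge1$ and $\kappa+2q\le k$. With one call to $\mathcal A$ and polynomial additional time, one can sample $Z\subseteq Y$ with $|Z|\le\kappa+2q$ and the following property. For all fixed $R\subseteq V\setminus Y$ and $D\subseteq Y$ with $\eta=|D|/q\le1/2$, the set $Y'=(Y\setminus D)\cup R$ satisfies
\[
\E f((Z\setminus D)\cup R)\ge\alpha\OPT_\kappa(Y')-4\eta\OPT_k(Y').
\]
\end{lemma}
\begin{proof}
Start with $H=\varnothing$. Let $Q$ always denote the $q$ elements of $Y\setminus H$ with the largest positive marginals to $H$, or all elements with positive marginal if there are fewer. While $|H|<q$ and $|Q|=q$, sample $e\in Q$ with probability proportional to $1/f(e\mid H)$, record $w_e=f(e\mid H)$, and add $e$ to $H$. At the end, run $\mathcal A$ on $Y\setminus(H\cup Q)$ to obtain $A$, and return $Z=A\cup H\cup Q$.

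Every $x\in Y\setminus(H\cup Q)$ has $f(x\mid H)\le f(H)/q$. Indeed, its marginal is zero if $|Q|<q$. Otherwise $|H|=q$, and its marginal is at most each recorded weight, because the $q$th largest marginal never increases.

In a sampling step, all elements of $Q$ contribute equally to the expected recorded weight. Hence $\E w(H\cap D)\le\eta\E f(H)$. Since $f(H)-w(H\cap D)\le f(H\setminus D)\le\OPT_k(Y')$, we get $\E f(H)\le2\OPT_k(Y')$.

Conditional on $H$, addition robustness applies to $R'=H\cup(Q\setminus D)\cup R$. It gives $\E f(A\cup R')\ge\alpha\OPT_\kappa(Y')$. Removing $A\cap D$ from $A\cup R'$ costs at most $\eta f(H)$. Removing $H\cap D$ afterwards costs at most $w(H\cap D)$. The expected total cost is at most $4\eta\OPT_k(Y')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:card}]
We use the checkpoint schedule of \cite{DFL25}. Assume $\eps<1/2$ and let $p=\lceil13/\eps\rceil$. If $k<p^3$, rerun $\mathcal A$ with capacity $k$ after every update. Otherwise set $\omega=\lfloor k/p^3\rfloor$, $L=p\omega$, $q=pL$ and $\kappa=k-4q\ge(1-4/p)k$.

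At time $iL$, apply Lemma~\ref{lem:buffer} to $X_{iL}$ to obtain $Z_i$. \emph{Target $i$} consists of the active elements that lie in $Z_i$ or were inserted after time $iL$. Until time $(i+2)L$ it has at most $\kappa+2q+2L\le k$ elements. Use target $0$ in $(0,L]$. For $i\ge1$, split $(iL,(i+1)L]$ into $p$ windows of length $\omega$, and choose one independently and uniformly. Switch from target $i-1$ to target $i$ at its start.

The output follows the target as in Section~\ref{sec:worst}, in any order, with at most $\lceil k/\omega\rceil+1\le2p^3+1$ insertions per step. It contains the target at all times outside the chosen windows. A fixed time lies outside them with probability at least $1-1/p$. In that case Lemma~\ref{lem:buffer} applies with $\eta\le2L/q=2/p$. Submodularity gives $\OPT_\kappa(X_t)\ge(\kappa/k)\OPT_t$. Therefore
\[
\E f(S_t)\ge\Bigl(1-\frac1p\Bigr)\Bigl(\alpha-\frac{12}p\Bigr)\OPT_t\ge(\alpha-\eps)\OPT_t.\qedhere
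\]
\end{proof}

\section{Conclusion and Further Questions}

With constant worst-case recourse, the randomized threshold for monotone submodular maximization is $1/2$ over matroids. Under a cardinality constraint it is $2-\sqrt2$ or $2/3$, according to the query budget. Deletions change none of these values.

Two questions remain. The first is whether recourse polynomial in $1/\eps$ suffices for matroids. Our exponential dependence comes from choosing each boundary among $1/\eps$ geometrically spaced bands. The second is the deterministic threshold under worst-case recourse. Our target is deterministic given the budgets, and randomness is used only to hide the times at which the output lags behind it.

\appendix
\section{Algorithmic Details}\label{app}

Let $n\ge2$ bound the number of elements inserted so far. In a local search at level $j$, invariant (I1) and Lemma~\ref{lem:weights}(a) bound $f(\{e\})$, for $e\in B$, by the total weight of $A_{<j}$ and of the elements of $B$ no heavier than $e$. So every weight ever computed satisfies
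\begin{equation}\label{eq:range}
f(\{e\})/n\le w_e\le f(\{e\}).
\end{equation}

\emph{Length of a local search.} Sort the singleton values, and split them into clusters wherever two consecutive values differ by a factor greater than $n$. A swap of $e$ for $o$ has $f(\{o\})>w_e\ge f(\{e\})/n$, so it never moves to a lower cluster. There are at most $n$ additions and at most $n^2$ swaps to a higher cluster. Between two such moves, the number of elements of $B$ in each cluster is fixed. By \eqref{eq:range}, the sum $\sum_{e\in B}\ln w_e$ then stays in an interval of length $O(n^2\log n)$. By \eqref{eq:gain}, the search makes $O(\eps^{-1}n^4\log n)$ moves in total.

\emph{Levels that need to be examined.} Call $j$ \emph{idle} if no inserted element has its singleton value in $[\Lambda^j,n\Lambda^{j+3}]$. Only $O(n\log n)$ levels are not idle. For an idle $j$, call an element \emph{small} or \emph{large} according to whether its value lies below or above this interval.

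By \eqref{eq:range}, no weight has ever been in $[\Lambda^j,\Lambda^{j+3}]$. Thus $A_j=Z_j=\varnothing$ and $b_{j+1}=\Lambda^{j+1}$, both now and in every candidate. Every active large element lies in $P_{j+1}$, since otherwise (I1) and (I2) would bound its value by $(n+2)\Lambda^{j+2}$. The searches at levels $j$ and $j+1$ start from the same set of large elements and use the same function $g$. In both searches, small elements are never violators and unspanned large elements always are. Spanned large elements face identical tests. The two searches therefore make the same moves, and the two candidates agree on profitability and affordability.

If there are no small elements, no element remains unspanned, so the two candidates are the same state. This proves the claim about sufficiently low levels in Section~\ref{sec:target}. To find the lowest qualifying level, it suffices to examine the non-idle levels and one level in each maximal run of idle levels. Only polynomially many levels differ from their initial state, and the budgets can be generated as time advances. Each step therefore takes polynomial time.

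\end{document}
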